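\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cY}{\mathcal Y}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\tom}{\tilde\omega}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}
\title[Heavy Lagrangians and mirror symmetry]{Heavy Lagrangians and
homological mirror symmetry for Lagrangian and orthogonal Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

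\begin{abstract}
We prove homological mirror symmetry for all Lagrangian Grassmannians and all
maximal orthogonal Grassmannians, with the Fukaya category of closed embedded
monotone Lagrangians on the homogeneous side. More generally, for a monotone
flag manifold of any classical group, we generate and compute the summand of
the Fukaya category attached to each field factor of quantum cohomology. The
main step is a converse to a theorem of Entov and Polterovich: in a simply
connected monotone manifold, a heavy spin monotone Lagrangian with abelian
fundamental group has non-zero Floer cohomology for some rank one local system.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In this paper, we compute the monotone Fukaya categories of the Lagrangian
Grassmannians $LG(n,2n)$ and the spinor varieties $OG(n,2n)$. The generators
are embedded Lagrangians with rank one local systems. We find them through
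spectral invariants, without computing a disc potential.

Let $X=G/P$ be a flag manifold of complex dimension $d$ with a monotone
K\"ahler form. Its Fukaya category has a component $\cF(X)_w$ for each
$w\in\C$. Rietsch \cite{Ri} associated to $X$ a smooth affine $d$-fold
$X^\vee$ with a regular function $W$, and Kontsevich's homological mirror
symmetry conjecture predicts equivalences
\begin{equation}\label{eq:hms}
D^\pi\cF(X)_w\simeq D^\pi\mathrm{Sing}(W^{-1}(w)),\qquad w\in\C .
\end{equation}
The closed string statement $\mathrm{Jac}(W)\cong QH(X)$ is known in all types
\cite{Ri,Ch}. When $QH(X)$ is semisimple, the main obstacle to \eqref{eq:hms}
is to find a non-zero Lagrangian brane for every factor of $QH(X)$. We do this
for all the classical groups.

\begin{theorem}[Theorem \ref{thm:gen}, Corollary \ref{cor:hms}]\label{thm:main}
Let $X$ be a monotone coadjoint orbit of $Sp(n)$, $SO(n)$ or $U(n)$, and let
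$e$ be the unit of a one-dimensional factor of $QH(X)$. There is a closed,
embedded, stably parallelizable, monotone Lagrangian $L\subset X$ with a rank
one local system whose $e$-summand split-generates the $e$-summand of the
Fukaya category. This summand of the category is equivalent to $D^\pi(Cl_d)$,
where $Cl_d$ is the complex Clifford algebra on $d$ generators.

If $QH(X)$ is semisimple, then \eqref{eq:hms} holds. In particular it holds for
$LG(n,2n)$ and $OG(n,2n)$, for every $n$.
\end{theorem}

\begin{remark}
We work over $\C$ with quantum parameters equal to $1$. The theorem makes no
claim about non-reduced factors of $QH(X)$, which occur for some flag
manifolds, or about the exceptional groups.
\end{remark}

Earlier work on \eqref{eq:hms} has concentrated on quadrics \cite{Sm,Sh} and on
type A. Nishinou--Nohara--Ueda \cite{NNU} computed the disc potential of
Gelfand--Cetlin tori, and Castronovo \cite{Ca} used it to prove \eqref{eq:hms}
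for $Gr(k,p)$ with $p$ prime. The monotone torus already misses summands for
$Gr(2,4)$, where Nohara--Ueda \cite{NU} found non-zero objects on a fiber
diffeomorphic to $U(2)$. Evans--Lekili \cite{EL} proved generation results for
Lagrangians that are free orbits of a compact group. These arguments rely on
knowledge of the holomorphic discs or on homogeneity of the Lagrangian. Ours
needs neither.

In Section \ref{sec:floer}, we show that Floer cohomology is detected by
heaviness in the sense of Entov--Polterovich \cite{EP3}.

\begin{theorem}[Theorem \ref{thm:heavy}]\label{thm:introheavy}
Let $X$ be a closed simply connected monotone symplectic manifold and
$e\in QH^{\mathrm{ev}}(X)$ a non-zero idempotent. Let $L\subset X$ be a closed
connected spin monotone Lagrangian with abelian fundamental group. If $L$ is
$e$-heavy, then there is a rank one local system $\rho$ on $L$ such that
$\CO(e)\neq0$ in $HF(L_\rho,L_\rho)$.
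\end{theorem}

The opposite implication is well known \cite{EP3,FOOO,LZ}. To prove Theorem
\ref{thm:introheavy}, we lift a Postnikov tower of the diagonal from the
wrapped category of $T^*(L\times L)$ to the Fukaya category of $X\times\bar X$.
The filtration which relates the two categories is a version of those of Oh
\cite{Oh} and Borman--Sheridan--Varolgunes \cite{BSV}. The use of local systems
of infinite rank follows Abouzaid \cite{Ab2}.

In Section \ref{sec:GC}, we decompose a classical flag manifold into smooth
isotropic fibers. For $U(n)$ and $SO(n)$ these are the fibers of the
Gelfand--Cetlin system \cite{GS}, whose topology is studied in
\cite{BMZ,CKO,CK,CL}. For $Sp(n)$ the eigenvalues of minors do not suffice.
Integrable systems in this case were constructed by Harada \cite{Ha} and,
through toric degenerations, by Harada--Kaveh \cite{HK}. To have smooth fibers
we use a different degeneration, which has only Morse--Bott singularities.

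In Section \ref{sec:flag}, we use a theorem of Mak--Sun--Varolgunes \cite{MSV}
to find an $e$-heavy fiber. We show that it is a monotone Lagrangian, and
deduce Theorem \ref{thm:main}.

\section{Floer theory near a heavy Lagrangian}\label{sec:floer}

\subsection{The monotone Fukaya category and spectral invariants}

Let $(X,\omega)$ be closed and simply connected, of dimension $2d>0$, with
$[\omega]=2\kappa c_1$ and $\kappa>0$. A Lagrangian $L$ is \emph{monotone} if
$\omega=\kappa\mu$ on $\pi_2(X,L)$. We use the $\Z/2$-graded monotone Fukaya
category over $\C$, defined with perturbation data as in \cite{Se,Sh}. Its
operations satisfy the $A_\infty$-relations, except that $\mu^1\circ\mu^1$ is
the difference of the counts of Maslov index two discs on the two branes.
We write $\CO\colon QH(X)\to HF(K,K)$ for the closed--open map of a brane $K$.
An idempotent $e$ splits off a summand $eK$ of each brane, and hence a summand
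of the split-closed category. We call $e$ a \emph{field idempotent} if
$e\,QH(X)=\C e\neq0$.

\begin{theorem}[{\cite[Corollary 2.19]{Sh}; see \cite{EL} for general
idempotents}]\label{thm:criterion}
If $e$ is a field idempotent and $\CO(e)\neq0$ in $HF(K,K)$, then $eK$
split-generates the $e$-summand of the Fukaya category.
\end{theorem}

For Hamiltonian Floer theory we follow the cohomological conventions of
\cite{MSV}, so the differential increases the action $\cA$ and the index. For a
one-periodic orbit $x$ of a non-degenerate $H$, the real number
\[
\deg^\omega x=|x|-\cA_H(x)/\kappa
\]
does not depend on the capping. Here and below, the degree of a chain is the
largest degree of a generator occurring in it. We set
\begin{equation}\label{eq:spec}
c(e;H)=-\kappa\min\{\deg^\omega z : z\in CF(H)\text{ is a cocycle
representing }e\}
\end{equation}
and extend by continuity to all $H$. This is the usual spectral invariant of
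the idempotent $\sum_jT^{-2\kappa j}e_j$ over the Novikov field, where
$e_j\in H^{2j}(X)$ are the components of $e$. For autonomous $H$ one has
\[
c(e;H)\le\zeta_e(H):=\lim_{k\to\infty}c(e;kH)/k .
\]
A non-empty compact set $K$ is \emph{$e$-heavy} if $\zeta_e(H)\le\max_KH$ for
all $H$. Heavy sets are non-displaceable \cite{EP3}.

Put $Y=X\times\bar X$, with the background class $w_2$ pulled back from the
second factor, so that the diagonal $\Delta$ is a brane. The background class
only affects signs. Both factors of $QH(Y)=QH(X)\otimes QH(\bar X)$ map
isomorphically to $HF(\Delta,\Delta)$, which we identify with $QH(X)$. Let
$\bar e\in QH(\bar X)$ correspond to $e$, and put $\epsilon=e\otimes\bar e$.
For a Hamiltonian $G$ on $X$, let $\Gamma_G\subset Y$ be the graph of its
time-one map, with the convention that $HF(\Gamma_G,\Delta)=HF(G)$. This
identification preserves spectral invariants \cite{LZ}.

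\subsection{A degree filtration}\label{sec:filt}

For the rest of this section, $L$ is a closed connected spin monotone
Lagrangian with abelian fundamental group, and $Q=L\times L\subset Y$.

Choose a bumpy metric on $L$, so that the set $\mathcal S$ of lengths of closed
geodesics is finite in bounded intervals. Scale it so that
$\{|p|\le5\}\subset T^*L$ is a Weinstein neighborhood of $L$. Near $Q$ we
identify $Y$ with $T^*Q$. Then $\Delta$ becomes the conormal bundle $N$ of the
diagonal of $Q$, and the background class is trivial there. Let $\lambda$ be the
Liouville form of $T^*Q$ and put $r^2=(|p_1|^2+|p_2|^2)/2$. We call
$U=\{r\le1\}$ the \emph{core} and $\{1\le r\le2\}$ the \emph{neck}.

Let $h\colon X\to[0,4]$ be a non-decreasing function of $|p|$, smooth away
from $L$, which equals $|p|$ for $|p|\le3$, is strictly concave for $3<|p|<4$,
and is constant elsewhere. Let $\phi$ be a smooth convex function, constant
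near $0$, with $\phi(t)=t$ for $t\ge1$. For $a>2$ set
\[
H_a=\phi(ah).
\]
If $a\notin\mathcal S$, the one-periodic orbits of $H_a$ are of two kinds.
\begin{itemize}
\item Orbits in $\{|p|<1/2\}$. Their actions, computed in $T^*L$, are of the
form $\phi(t)-t\phi'(t)\ge0$.
\item Orbits outside $\{|p|\le3\}$. Their actions modulo $\kappa\Z$ are
\begin{equation}\label{eq:outer}
A_\ell(a)=\max_t\,(a h(t)-\ell t),\qquad
\ell\in\mathcal S\cup\{0\},\ \ell<a .
\end{equation}
The maximum is attained where $h\geq 3$, so $A_\ell'(a)\ge3$.
\end{itemize}

Fix a countable dense set $\mathcal D\subset(2,\infty)\setminus\mathcal S$. For
$a\in\mathcal D$ choose non-degenerate Hamiltonians $G_{a,k}$ which equal $H_a$
on $\{1/2\le|p|\le3\}$ and converge smoothly to $H_a$ as $k\to\infty$. A
generic choice makes the graphs of $G_{a,k}$ and $G_{a',k'}$ transverse, and in
general position with $\Delta$, whenever $0<|a-a'|<\min\mathcal S$. No other
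pairs of graphs will be used. All these graphs are conical on the neck.

Let $R=\C[\pi_1Q]$. An $R$-module $M$, of any dimension, is a local system on
$Q$ and gives an object $Q_M$. Each chord contributes to a Floer complex the
space of all linear maps between the fibers at its ends. We need the operations
for sequences of objects
\[
(\Gamma_{G'},\Gamma_G,\Delta,Q_{M_1},\dots,Q_{M_k})
\]
and their subsequences. For these we choose perturbation data such that
\begin{enumerate}
\item all Hamiltonian terms are supported in the interior of $U$, and the Floer
data of pairs among $\Gamma_{G'},\Gamma_G,\Delta$ have no Hamiltonian term;
\item all almost complex structures are of contact type on the neck.
\end{enumerate}
The neck contains no chord and, by exactness, no bubble. Hence generic such
data are regular. We extend them arbitrarily to all other sequences of objects.
A generator is \emph{inner} if it lies in $U$, and \emph{outer} otherwise. Each
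of our Lagrangians meets $U$ in a connected exact Lagrangian of Maslov class
zero. Grading $Q$ and $N$, and grading the graphs by isotopy from $N$, gives
each inner generator $x$ an index $|x|\in\Z$.

Let $\varrho(r)$ vanish for $r\le1$, have positive derivative for $r>1$, and
equal $r$ near $r=2$. Let $\tom$ be the closed form equal to
$d(\varrho(r)\lambda/r)$ on $\{r\le2\}$ and to the symplectic form elsewhere.
It vanishes on $U$ and on all our Lagrangians. It tames our almost complex
structures on $Y\setminus U$, and it equals $\kappa\mu$ on $\pi_2(Y,U)$.

\begin{lemma}\label{lem:deg}
Put $\deg x=|x|$ for inner generators and $\deg x=\deg^\omega x$ for outer
generators. If $u$ is a rigid polygon with inputs $x_1,\dots,x_k$ and output
$x_0$, then
\begin{equation}\label{eq:deg}
\deg x_0=\sum_{i=1}^k\deg x_i+2-k-\tom(u)/\kappa,\qquad \tom(u)\ge0 .
\end{equation}
If all the $x_i$ are inner, then $\tom(u)\in2\kappa\Z$, and $\tom(u)=0$ exactly
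when $u$ lies in $U$.
\end{lemma}

\begin{proof}
For an outer generator $x$ of a pair $(K,K')$, choose a strip $v$ with boundary
on $K,K'$ which runs from a path in $U$ to $x$. It exists because $Y$ is simply
connected. Transporting the gradings along $v$ gives an index $|x,v|$. The
symplectic form is $\tom+d\beta$, where $\beta=(1-\varrho/r)\lambda$ is
supported in $\{r\le2\}$ and equals $\lambda$ on $U$. Our Hamiltonians are
homogeneous on the neck, so the primitives of $\lambda$ that they determine on
the graphs vanish there. Stokes' theorem therefore shows that the action of
$(x,v)$ is $\tom(v)$. Thus
\[
\deg x=|x,v|-\tom(v)/\kappa .
\]
This formula also holds for inner generators, with $v$ constant.

Attach such strips $v_i$ at the corners of $u$ to get a disc $\hat u$. Each of
our Lagrangians $K$ is contained in $U$, or is simply connected with $K\cap U$
connected. So the boundary arcs of $\hat u$ can be pushed into $U$ along the
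Lagrangians, and $\hat u$ defines a class in $\pi_2(Y,U)$. The index formula
and monotonicity give
\[
2-k=|x_0,v_0|-\sum_{i\ge1}|x_i,v_i|+\mu(\hat u),\qquad
\kappa\mu(\hat u)=\tom(u)+\sum_{i\ge1}\tom(v_i)-\tom(v_0).
\]
Eliminating $\mu(\hat u)$ proves the equality in \eqref{eq:deg}. Outside $U$
the map $u$ is holomorphic and $\tom$ is taming. This gives $\tom(u)\ge0$, with
strict inequality if $u$ has an inner corner and leaves $U$. Finally,
$\mu(\hat u)$ is even because $Q$ is oriented.
\end{proof}

On inner generators we can thus write $\mu^k=\sum_{j\ge0}\mu^k_j$, where
$\mu^k_j$ has degree $2-k-2j$. By the maximum principle, the leading terms
$\mu_0^k$ are the operations for the conical completions of our Lagrangians in
$T^*Q$. We call them the \emph{local} operations.

\subsection{A Postnikov tower for the diagonal}

Let $\mathcal W$ be the wrapped Fukaya category of $T^*Q$, let $F$ be a
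cotangent fiber, and let $A=\hom_{\mathcal W}(F,F)$. Abouzaid \cite{Ab1} proved
that every object of $\mathcal W$ is isomorphic to a finite twisted complex of
shifts of $F$, and that $H^*(A)\cong H_{-*}(\Omega Q)$. In particular $H^*(A)$
vanishes in positive degrees, and $H^0(A)=R$. We enlarge $\mathcal W$ by
allowing objects $K_M$, where the $R$-module $M$ is viewed as a local system on
all of $T^*Q$. Let $\cY=\hom(F,-)$, a functor to $A$-modules. We normalize the
gradings and the identification $H^0(A)=R$ so that $\cY(Q_M)$ is the module $M$
in degree zero.

\begin{lemma}\label{lem:local}
Let $T_0$ be a finite twisted complex in $T^*Q$ built from $N$ and objects
$Q_{M'}$. Suppose that $H^i(\cY T_0)=0$ for $i>-m$. Then:
\begin{enumerate}
\item $H^i\hom(T_0,Q_M)=0$ for $i<m$, and $\cY$ identifies $H^m\hom(T_0,Q_M)$
with $\mathrm{Hom}_R(H^{-m}(\cY T_0),M)$;
\item $HW^i(N,T_0)=0$ for $i>m_1-m$, where $m_1$ depends only on $N$.
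\end{enumerate}
\end{lemma}

\begin{proof}
Consider the map $\hom(K,Q_M)\to\hom_A(\cY K,M)$. If $K=F_V$, then
$\cY K=V\otimes A$ and both sides compute $\mathrm{Hom}_\C(V,M)$, so the map is
a quasi-isomorphism. Since $M'$ has no holonomy around a disc in $T^*Q$, the
assignment $K\mapsto K_{M'}$ is an $A_\infty$-functor. Hence $Q_{M'}$ is a
finite twisted complex of shifts of $F_{M'}$. So the map is a
quasi-isomorphism for $K=Q_{M'}$ and $K=N$, and therefore for $K=T_0$. Now (1)
follows from the standard $t$-structure on modules over the connective algebra
$A$. Part (2) follows by writing $N$ as a finite twisted complex of shifts of
$F$.
\end{proof}

Let $w_\Delta\in\C$ be the count of Maslov index two discs on $\Delta$. Let
$w_Q\in R$ be the count on $Q$, with each disc weighted by its boundary class.
Call $M$ \emph{admissible} if $w_Q$ acts on it as $w_\Delta$. In that case
$Q_M$ and $\Delta$ lie in the same component of the Fukaya category of $Y$.

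\begin{prop}\label{prop:tower}
For every $m$ there is a twisted complex
$T=(\Delta\oplus\bigoplus_{i=1}^lQ_{M_i}[n_i],\delta)$ in $Y$ with the
following properties. The $M_i$ are admissible. The differential $\delta$ maps
each summand to later ones, and $\delta=\sum_{j\ge0}\delta_j$ with
$\deg\delta_j=1-2j$. The local twisted complex $T_0$ defined by $\delta_0$
satisfies $H^i(\cY T_0)=0$ for $i>-m$.
\end{prop}

\begin{proof}
For $m\ll0$ we may take $T=\Delta$. Suppose $T$ has been constructed for $m$,
and put $M=H^{-m}(\cY T_0)$. The space $\hom(T,Q_M)$ is concentrated in
finitely many degrees. It carries the twisted differential $D=\sum_{j\geq 0}D_j$,
where $D_j$ has degree $1-2j$ and $D_0$ is the local differential. The
$A_\infty$-relations give
\[
D^2=\pm(w_Q-w_\Delta),
\]
where the right side acts through $M$. The degree zero part of this equation
says that $D_1$ is a null-homotopy of $\pm(w_Q-w_\Delta)$ for $D_0$. So
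$w_Q-w_\Delta$ annihilates $H^m(D_0)=\mathrm{Hom}_R(M,M)$, and $M$ is
admissible. (Disc counts are compared through a cocycle in the same way in
\cite{CHL,KLZ}.) In particular $D^2=0$.

Let $f_0$ be a $D_0$-cocycle of degree $m$ representing $\mathrm{id}_M$. If
$D(f_0+\dots+f_{j-1})$ has degree at most $m+1-2j$, with $j\geq 1$, then its
component of that degree is $D_0$-closed. By Lemma \ref{lem:local}(1) it equals
$-D_0f_j$ for some $f_j$ of degree $m-2j$. After finitely many steps we obtain
a $D$-cocycle $f=\sum f_j$. Set
\[
T'=\mathrm{Cone}(f\colon T\to Q_M[m])[-1].
\]
Its local part is $\mathrm{Cone}(f_0)[-1]$. As $\cY f_0$ is an isomorphism on
$H^{-m}$, the complex $T'$ satisfies the proposition for $m+1$.
\end{proof}

\subsection{Heaviness implies non-vanishing}

\begin{prop}\label{prop:notheavy}
If $\CO(\epsilon)=0$ in $HF(Q_M,Q_M)$ for every admissible $M$, then $L$ is not
$e$-heavy.
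\end{prop}

\begin{proof}
Suppose that $L$ is $e$-heavy. Take $T$ from Proposition \ref{prop:tower} with
$m>m_1+1/\kappa$. By Lemma \ref{lem:local}(2),
\begin{equation}\label{eq:vanish}
HW^i(N,T_0)=0\qquad\text{for } i\ge-1/\kappa .
\end{equation}

\emph{Step 1: lifting $e$.} There is an exact triangle $T\to\Delta\to P$, where
$P$ is an iterated cone of the $Q_{M_i}$. For $f\in HF(\Delta,Q_{M_i})$ we have
$f\circ e=\CO(\epsilon)\circ f=0$. Composition with the idempotent $e$ acts on
the long exact sequences of these cones, so it also annihilates $HF(\Delta,P)$.
Hence $e\in HF(\Delta,\Delta)$ lifts to a class $\tilde e\in HF(\Delta,T)$.

Use the canonical isomorphism $\Gamma_G\cong\Delta$ to view $\tilde e$ in
$HF(\Gamma_G,T)$. Let $s(G)$ be the least value of $\deg z$ over cocycles $z$
representing it. After passing to subsequences, $s(G_{a,k})$ converges to a
number $s(a)$ for each $a\in\mathcal D$. The projection
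$\hom(\Gamma_G,T)\to\hom(\Gamma_G,\Delta)$ does not increase $\deg$ and sends
$\tilde e$ to $e$. The inner orbits of $H_a$ have non-negative action in
$T^*L$, so $\deg^\omega\le\deg+o(1)$ as $k\to\infty$. By \eqref{eq:spec} and
heaviness,
\begin{equation}\label{eq:lower}
s(a)\ge-c(e;H_a)/\kappa\ge-\phi(0)/\kappa\ge-1/\kappa .
\end{equation}

\emph{Step 2: $s$ is non-increasing and Lipschitz.} Let $a<a'$ in $\mathcal D$
be so close that $H_{a'}-H_a$ is $C^2$-small. Let $G=G_{a,k}$ and
$G'=G_{a',k'}$ with $k,k'$ large. The generators of
$\hom(\Gamma_{G'},\Gamma_G)$ are the critical points of a small generating
function $f$, and $\deg^\omega=\mathrm{ind}-f/\kappa$. The spectral invariant
of the canonical isomorphism $\Gamma_{G'}\to\Gamma_G$ is close to zero. So this
isomorphism is represented by a cocycle $\theta$ made of critical points of
index zero. The inner ones have $\deg=0$. The outer ones lie near
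$\{h=\max h\}$, where $f$ is close to $(a'-a)\max h>0$, so they have $\deg<0$.
Hence $\deg\theta\le0$, and Lemma \ref{lem:deg} gives $s(G')\le s(G)$.

The same argument with $-f$ represents the inverse isomorphism by a cocycle of
degree at most $5(a'-a)/\kappa$. It follows that
\[
0\le s(a)-s(a')\le5(a'-a)/\kappa .
\]
Thus $s$ extends to a non-increasing Lipschitz function on $(2,\infty)$.

\emph{Step 3: $s$ is eventually a constant integer.} The number $s(G)$ is the
degree of a generator, and outer generators occur only in the summand $\Delta$
of $T$. Therefore, for $a\notin\mathcal S$,
\[
s(a)\in\Z\ \cup\ \bigcup_{\ell<a}\bigl(\Z-A_\ell(a)/\kappa\bigr).
\]
Since $A_\ell'\ge3$, we get $s'(a)\le-3/\kappa$ at almost every $a$ with
$s(a)\notin\Z$. By \eqref{eq:lower}, the monotone function $s$ has a finite
limit. Unless it is eventually a constant integer, it eventually avoids $\Z$,
and then it tends to $-\infty$, which is impossible. So there is an integer
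$n_0\ge-1/\kappa$ with $s(a)=n_0$ for all large $a$.

\emph{Step 4: passing to leading terms.} Choose large $a_1<a_2<\cdots$ in
$\mathcal D$, tending to infinity, with consecutive terms as close as in
Step 2. Choose them outside the discrete set of $a$ for which some
$A_\ell(a)/\kappa$ is an integer. Put $G_i=G_{a_i,k_i}$ with $k_i$ large. Then
the outer generators of $\hom(\Gamma_{G_i},T)$ have degrees bounded away from
$n_0$, and so $s(G_i)=n_0$.

Let $z$ represent $\tilde e$ in $\hom(\Gamma_{G_i},T)$, with $\deg z\le n_0$.
Its component $z^0$ of degree $n_0$ is inner, and it is a local cocycle by
Lemma \ref{lem:deg}. It is not a local coboundary. Indeed, if $z^0=D_0y$ with
$y$ inner of degree $n_0-1$, then $\deg(z-Dy)<n_0$, contrary to $s(G_i)=n_0$.

Start with such a $z_1$, and put $z_{i+1}=\mu^2(z_i,\theta_i)$, where
$\theta_i$ is the cocycle from Step 2 and the product is that of twisted
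complexes. Then $\deg z_{i+1}\le n_0$ and
$z_{i+1}^0=\mu^2_0(z_i^0,\theta_i^0)$. Here $\theta_i^0$ is the degree zero
part of $\theta_i$. Its class lies in the local group
$HF^0(\Gamma_{G_{i+1}},\Gamma_{G_i})\cong H^0(L)=\C$, so it is a multiple of
the continuation element. Since every $[z_i^0]$ is non-zero, $[z_1^0]$ survives
all local continuation maps. The direct limit of the local groups
$HF^{n_0}(\Gamma_{G_i},T_0)$ along these maps is $HW^{n_0}(N,T_0)$
\cite{AS,GPS}. This contradicts \eqref{eq:vanish}.
\end{proof}

\begin{theorem}\label{thm:heavy}
If $L$ is $e$-heavy, then there are rank one local systems $\rho,\rho'$ on $L$
such that $\CO(e\otimes\bar e)\neq0$ on $L_\rho\times L_{\rho'}\subset Y$. In
particular $\CO(e)\neq0$ in $HF(L_\rho,L_\rho)$.
\end{theorem}

\begin{proof}
The ring $R$ is commutative, Noetherian and regular. Let $C$ be the $R$-linear
self Floer complex of $Q$ with the universal local system, which has rank one
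over $R$. It is a finite free complex over $R$. Let $E=\CO(\epsilon)\in H(C)$.
For each $M$, the natural chain map $C\to CF(Q_M,Q_M)$ sends $E$ to
$\CO(\epsilon)$. So $E\neq0$ by Proposition \ref{prop:notheavy}.

Choose a maximal ideal $\mathfrak m$ in the support of $E\cdot H(C)$ and a
regular system of parameters $t_1,\dots,t_k$ of $R_{\mathfrak m}$. Put
$C_i=C_{\mathfrak m}/(t_1,\dots,t_i)$. Multiplication by $E$ acts as an
idempotent on the long exact sequence of
$0\to C_i\xrightarrow{t_{i+1}}C_i\to C_{i+1}\to0$. This gives injections
\[
E\cdot H(C_i)\big/t_{i+1}E\cdot H(C_i)\hookrightarrow E\cdot H(C_{i+1}).
\]
By Nakayama's lemma and induction, $E\cdot H(C_k)\neq0$. But $C_k$ is the Floer
complex of the rank one local system $R/\mathfrak m$, which has the form
$\rho\boxtimes\rho'$. The last assertion follows from the K\"unneth formula.
\end{proof}

\section{Gelfand--Cetlin fibers for the classical groups}\label{sec:GC}

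Let $\F$ be $\R$, $\C$ or $\HH$, and let $G_k$ be $O(k)$, $U(k)$ or $Sp(k)$
accordingly. Its Lie algebra $\mathfrak g_k\cong\mathfrak g_k^*$ consists of
the skew-Hermitian $k\times k$ matrices over $\F$. On an orbit of $G_n$, the
upper left minor $x\mapsto x^{(k)}$ is the moment map of $G_k$. A $G_k$-orbit
is determined by its characteristic polynomial, where for $\F=\HH$ we regard
$x$ as a complex matrix of size $2k$.

Each orbit carries \emph{eigenbundles} $V_c$. For $\F=\C$, their fibers are the
eigenspaces of $\sqrt{-1}\,x$, with $c\in\R$. For $\F=\R,\HH$, we take these
complex eigenspaces for $c>0$, together with the $\F$-vector space
$V_0=\ker x$.

\subsection{Towers of sphere bundles}

Consider a closed connected manifold $L$ with a finite family of vector
bundles. At most one of them is real, and the others are complex or
quaternionic.

\begin{defn}
Such data are \emph{standard} if $L\cong T^a\times L_0$, where:
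\begin{enumerate}
\item $L_0$ is stably parallelizable, and $\pi_1L_0$ is finite and abelian;
\item the bundles are pulled back from stably trivial bundles on $L_0$;
\item if the real bundle has rank two and is non-trivial, then its Euler class
takes the value $2$ on an element of $\pi_2L_0$.
\end{enumerate}
An \emph{elementary move} is one of the following two operations. The first
adds a trivial line to a bundle of the family, possibly a zero bundle. The
second replaces $L$ by a component of the sphere bundle $S(V)$ of a member $V$,
replaces $V$ by the complement $v^\perp$ of the tautological vector, and pulls
back the other members.
\end{defn}

\begin{lemma}\label{lem:moves}
Elementary moves preserve standard data.
\end{lemma}

\begin{proof}
A stably trivial real or complex line bundle is trivial. This settles the first
move. It also settles the second move if $V$ is such a line bundle or a trivial
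real plane bundle, since then $L$ is unchanged or gains a circle factor, and
$v^\perp$ is trivial.

In the remaining cases we replace $L_0$ by $S(V)$. Both $TS(V)$ and $v^\perp$
are stably trivial. Suppose that the spheres have dimension at least two. Then
$\pi_1$ is unchanged and $\pi_2S(V)\to\pi_2L_0$ is onto. A new real plane
bundle $v^\perp$ restricts to $TS^2$ on a fiber. So (1)--(3) hold.

Finally, suppose that $V$ is a non-trivial real plane bundle. By (3), the fiber
of $S(V)$ generates a central subgroup of $\pi_1S(V)$ of order at most two.
Since $w_2(V)=0$, some class in $H^1(S(V);\Z/2)$ is non-zero on the fiber.
Hence $\pi_1S(V)\cong\pi_1L_0\times\Z/2$.
\end{proof}

\subsection{The unitary and orthogonal groups}

Let $O\subset\mathfrak g_{k+1}$ and $O'\subset\mathfrak g_k$ be orbits such
that
\[
C(O,O')=\{x\in O: x^{(k)}\in O'\}
\]
is non-empty. Write $y=x^{(k)}$, let $v\in\F^k$ be the last column of $x$ above
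the diagonal, and let $v_c$ be its component in $V_c(y)$. The next lemma is the
usual description of Gelfand--Cetlin fibers \cite{CKO,CK}, with the
eigenbundles recorded.

\begin{lemma}\label{lem:border}
Let $\F=\R$ or $\C$. Then $C(O,O')\to O'$ is the fiber product of the sphere
bundles $S(V_c)$, for $c$ in some set $I$. For $c\in I$ we have
$V_c(x)=v_c^\perp\subset V_c(y)$. For $c\notin I$, the bundle $V_c(x)$ is
$V_c(y)$ or the sum of $V_c(y)$ with a trivial line. The symplectic forms of
$O$ and $O'$ have the same pullback to $C(O,O')$.
\end{lemma}

\begin{proof}
Let $\chi_x,\chi_y$ be the characteristic polynomials of $\sqrt{-1}\,x$ and
$\sqrt{-1}\,y$, and let $b$ be the last diagonal entry of $\sqrt{-1}\,x$. Then
\[
\frac{\chi_x(t)}{\chi_y(t)}=t-b-\sum_c\frac{|v_c|^2}{t-c},
\]
where the sum is over all eigenvalues. So, given $y$, the condition $x\in O$
amounts to prescribing $b$ and the norms $|v_c|$. In the real case $b=0$, the
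vector $v_0$ is real, and $v_{-c}=\bar v_c$. This proves the first claim, with
$I=\{c:v_c\neq0\}$.

The $c$-eigenvectors of $\sqrt{-1}\,x$ with last coordinate zero form
$V_c(y)\cap v_c^\perp$. An eigenvector with non-zero last coordinate can exist
only if $v_c=0$, and then the last coordinate trivializes $V_c(x)/V_c(y)$. This
gives the eigenbundles. Finally, the stabilizer of $y$ is transitive on the
product of spheres, so $C(O,O')$ is a $G_k$-orbit. The last claim is therefore
the identity $\langle x,[A,B]\rangle=\langle y,[A,B]\rangle$ for
$A,B\in\mathfrak g_k$.
\end{proof}

\subsection{The symplectic group}\label{sec:Sp}

Let $\F=\HH$. Write $\HH^{k+1}=\C^{2k}\oplus\Pi$ with $\Pi=\C^2$. Let $j$ be
the quaternionic structure and $\Omega=\Omega'\oplus\Omega''$ the complex
symplectic form. In this subsection we multiply by $\sqrt{-1}$, so that
elements of $\mathfrak g_{k+1}$ are Hermitian matrices $x$ with
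$jxj^{-1}=-x$.

The positive parts $\xi=x_+$ of the elements $x\in O$ lie in one
$U(2k+2)$-orbit $\hat O$. This is a K\"ahler flag manifold, on which
$E=\operatorname{im}\xi$ is a holomorphic subbundle of rank at most $k+1$. Put
\[
\Omega_t=\Omega'\oplus t\,\Omega'',\qquad
Z=\{(\xi,t)\in\hat O\times\C:\Omega_t|_E=0\}.
\]
The map $x\mapsto x_+$ identifies $O$ with the fiber $Z_1$. Its inverse
$\xi\mapsto\xi-j\xi j^{-1}$ is the moment map of $Sp(k+1)$. So it is a
symplectomorphism, up to a constant factor which plays no role below.

\begin{lemma}\label{lem:MB}
The space $Z$ is smooth, and $t\colon Z\to\C$ is a holomorphic Morse--Bott
function with critical locus $B=\{t=0,\ \Pi\subset E\}$. If $B\ne\emptyset$,
its complex codimension in $Z$ is $4m$, where $m=k+2-\rk E\ge1$.
\end{lemma}

\begin{proof}
The space $Z$ is the zero set of a section of $\Lambda^2E^*$. Its derivatives
in the directions of $\hat O$ span the forms which vanish on
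$\Lambda^2(E\cap\ker\Omega_t)$. This is all of $\Lambda^2E^*$ away from $B$.
Along $B$ the cokernel is $\Lambda^2\Pi^*$, which is spanned by the derivative
in $t$. Thus $Z$ is smooth and $t$ has critical locus $B$.

On $B$ we have $E=E'\oplus\Pi$ with $E'\subset\C^{2k}$ isotropic. So $B$ is a
flag bundle over an isotropic Grassmannian, and is smooth. Write the subspaces
near $E$ as graphs of maps $\varphi$ from $E$ to its Hermitian complement, and
let $e_1,e_2$ be a symplectic basis of $\Pi$. One of the equations of $Z$ is
\[
t=-\Omega'(\varphi e_1,\varphi e_2).
\]
Linearizing the others identifies the normal space of $B$ in $Z$ with
$\mathrm{Hom}(\Pi,E'^{\Omega'}/E')$, where $E'^{\Omega'}$ is the symplectic
complement. This space has dimension $4m$, and the displayed quadratic form is
non-degenerate on it.
\end{proof}

Symplectic parallel transport from $t=1$ to $t=0$ therefore extends to a
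continuous surjection $\psi\colon O=Z_1\to Z_0$ with the following properties
\cite[Section 2]{Pe}. The set $\Sigma=\psi^{-1}(B)$ is a coisotropic
submanifold, and $\psi\colon\Sigma\to B$ is a smooth $S^{4m-1}$-bundle which is
its symplectic reduction. The restriction
$O\setminus\Sigma\to Z_0\setminus B$ is a symplectomorphism. The group $Sp(k)$
acts on $Z$ and preserves its fibers and its K\"ahler structure. Hence $\psi$
is equivariant and preserves the moment map.

For $\xi\in\hat O$ let $\eta=\xi^{(2k)}$ be its minor on $\C^{2k}$. Since
$\xi\ge0$, the image of $\eta$ is the projection of $E$ to $\C^{2k}$. Therefore
\begin{equation}\label{eq:Z0}
Z_0=\{\xi:\operatorname{im}\eta\text{ is isotropic}\},\qquad
B=\{\xi\in Z_0:\rk\eta=\rk\xi-2\}.
\end{equation}
If $\xi=\psi(x)$ and $y\in\mathfrak g_k$ is the quaternionic minor of $x$, then
$y=\eta-j\eta j^{-1}$. As $\operatorname{im}\eta$ is isotropic, this means
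$\eta=y_+$. By \eqref{eq:Z0}, the set $C(O,O')$ is either contained in $\Sigma$
or disjoint from it. We define
\[
\nu(x)=\text{the characteristic polynomial of }\psi(x)^{(2k+1)} .
\]

\begin{lemma}\label{lem:commute}
There are smooth $Sp(k)$-invariant functions on $\mathfrak g_{k+1}$ which
restrict to the coefficients of $\nu$ on $C(O,O')$, and whose Poisson brackets
vanish on $C(O,O')$.
\end{lemma}

\begin{proof}
The coefficients $f_i$ of the characteristic polynomial of $\xi^{(2k+1)}$
commute on $\hat O$, and their flows fix $\xi^{(2k+1)}$. By \eqref{eq:Z0} these
flows preserve the symplectic submanifolds $Z_0\setminus B$ and $B$. So the
$f_i$ also commute on each of these.

If $C(O,O')$ misses $\Sigma$, the functions $f_i\circ\psi$ are smooth and
commute near it. Otherwise they are smooth on $\Sigma$, and the brackets of any
smooth extensions to $O$ vanish on $\Sigma$, because $\Sigma\to B$ is the
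symplectic reduction. In either case, extend to $\mathfrak g_{k+1}$ and average
over $Sp(k)$. Brackets at points of $O$ depend only on the restrictions to $O$.
\end{proof}

\begin{lemma}\label{lem:borderH}
Let $L'\subset O'$ be a closed connected isotropic submanifold, and fix a
polynomial $\nu_0$. Each component of $\{x\in O: y\in L',\ \nu(x)=\nu_0\}$ is
an isotropic submanifold. Together with its eigenbundles, it is obtained from
$L'$ by elementary moves.
\end{lemma}

\begin{proof}
The set in question is $\psi^{-1}(\hat L)$. Here $\hat L$ consists of the
$\xi\in\hat O$ such that $\eta=y_+$ for some $y\in L'$ and $\xi^{(2k+1)}$ has
characteristic polynomial $\nu_0$; it lies in $Z_0$ by \eqref{eq:Z0}. Apply
Lemma \ref{lem:border} twice, with $\F=\C$. All the matrices are positive
semidefinite, so $0\notin I$ both times. Thus $\hat L$ is isotropic, and it is
obtained from $L'$ by elementary moves on the bundles $V_c$ with $c>0$. The
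parallel transport is a homotopy in $\hat O$, so $V_c(x)\cong\psi^*V_c(\xi)$
for $c>0$. The properties of $\psi$ show that $\psi^{-1}(\hat L)$ is an
isotropic submanifold. It remains to treat the kernels.

By \eqref{eq:Z0}, we have $x\in\Sigma$ exactly when
$\dim_\HH\ker x=\dim_\HH\ker y-1$. As in Lemma \ref{lem:border}, this holds
exactly when $v_0\neq0$, and then $\ker x=v_0^\perp\subset\ker y$. Away from
$\Sigma$, the map $\psi$ is a diffeomorphism, and $\ker x$ is $\ker y$ or the
sum of $\ker y$ with a trivial line.

On $\Sigma$ we have $\dim_\HH\ker y=m$. The group $Sp(\ker y)$ acts trivially
on $E=\operatorname{im}\eta\oplus\Pi$, so it fixes $\xi$ and acts on the sphere
$\psi^{-1}(\xi)\cong S^{4m-1}$. The map $x\mapsto v_0/|v_0|$ from this sphere
to $S(\ker y)\cong S^{4m-1}$ is equivariant, and its target is homogeneous. It
is therefore a covering, and hence a diffeomorphism. So $\psi^{-1}(\hat L)$ is
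the sphere bundle of $\ker y$ over $\hat L$, which is one more elementary move.
\end{proof}

\begin{defn}
Let $X$ be a component of an orbit $O_n\subset\mathfrak g_n$. Fix orbits
$O_k\subset\mathfrak g_k$ for $k<n$. If $\F=\HH$, also fix polynomials
$\nu_1,\dots,\nu_n$. A \emph{Gelfand--Cetlin fiber} is a component of the set
of $x\in X$ such that, for all $k$, we have $x^{(k)}\in O_k$ and, if $\F=\HH$,
$\nu(x^{(k)})=\nu_k$.
\end{defn}

Induction on $k$, using Lemmas \ref{lem:moves}, \ref{lem:border} and
\ref{lem:borderH}, gives the following.

\begin{prop}\label{prop:fibers}
A Gelfand--Cetlin fiber is a closed, embedded, stably parallelizable isotropic
submanifold. It is diffeomorphic to $T^a\times L_0$ with $\pi_1L_0$ finite and
abelian.
\end{prop}

\section{Fukaya categories of classical flag manifolds}\label{sec:flag}

\subsection{Finding a heavy fiber}

From now on $e$ is a field idempotent and $\zeta=\zeta_e$. We use the following
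results, in which $C$ is a constant depending only on $X$ and $e$.
\begin{enumerate}
\item[(Q1)] $\zeta$ is monotone, satisfies $\zeta(1)=1$, and is linear on
Poisson commutative subspaces. Moreover $\zeta(H)-C\le c(e;H)\le\zeta(H)$
\cite{EP1,EP2}.
\item[(Q2)] $|\zeta(F+G)-\zeta(F)-\zeta(G)|\le C\,\|\{F,G\}\|_{C^0}^{1/2}$
\cite{EPZ}.
\item[(Q3)] $\zeta(F^2)=\zeta(F)^2$ \cite[Section 1]{MSV}.
\end{enumerate}
By (Q1), if $H$ is constant on a heavy set, then $\zeta(H)$ is that constant.

\begin{lemma}\label{lem:cut}
Let $\beta\ge0$ be a smooth function with $\zeta(\beta)=0$. Then
$K=\beta^{-1}(0)$ is heavy. Suppose that $F_1,\dots,F_l$ commute with $\beta$
and that their mutual brackets vanish on $K$. Then
\[
\zeta\Bigl(\beta+\sum_i(F_i-\zeta(F_i))^2\Bigr)=0 .
\]
\end{lemma}

\begin{proof}
By monotonicity $K$ is non-empty. For any $H$ and $\delta>0$ we have
$H\le\max_KH+\delta+k\beta$ for large $k$, so $K$ is heavy.

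Let $\chi_\delta=\chi(\beta/\delta)$, where $\chi$ is a cutoff function equal
to $1$ near $0$. Let $F,G$ be polynomials in $\beta$ and the $F_i$. Then
$(1-\chi_\delta)F$ commutes with $F$ and vanishes on $K$, so
$\zeta(F)=\zeta(\chi_\delta F)$. Also
$\{\chi_\delta F,\chi_\delta G\}=\chi_\delta^2\{F,G\}$ tends uniformly to zero
with $\delta$. By (Q2), $\zeta$ is additive on such polynomials. The formula
now follows from (Q3).
\end{proof}

\begin{prop}\label{prop:heavyfiber}
If $X$ is a monotone coadjoint orbit of $Sp(n)$, $SO(n)$ or $U(n)$, then some
Gelfand--Cetlin fiber $L$ is $e$-heavy. This fiber is Lagrangian.
\end{prop}

\begin{proof}
The coefficients $g$ of the characteristic polynomials of all the $x^{(k)}$
commute. Hence $\beta=\sum_g(g-\zeta(g))^2$ has $\zeta(\beta)=0$. Its zero set
is of the form $\{x: x^{(k)}\in O_k\text{ for all }k\}$.

If $\F=\HH$, take the functions of Lemma \ref{lem:commute} for each pair
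$(O_{k+1},O_k)$ and evaluate them at $x^{(k+1)}$. Being $Sp(k)$-invariant, they
commute with all functions of $x^{(k)}$. They also commute with the invariant
functions of $x^{(l)}$ for $l>k$. So Lemma \ref{lem:cut} applies to all of them
together, and we replace $\beta$ by the function that it provides.

Now $\beta^{-1}(0)$ is a finite disjoint union of Gelfand--Cetlin fibers.
Choose a locally constant function near this set with distinct values on the
components, and multiply it by $\chi(\beta/\delta)$ for small $\delta$. The
product commutes with $\beta$. Applying Lemma \ref{lem:cut} to it shows that
one component $L$ is heavy.

G\"urel \cite{Gu} proved that a closed nowhere coisotropic submanifold whose
normal bundle has a non-vanishing section is displaceable. This applies to an
isotropic submanifold of dimension less than $d$. Since $L$ is
non-displaceable, it is Lagrangian.
\end{proof}

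\subsection{Monotonicity of the heavy fiber}

The next argument is a local version of the one which locates the special fiber
of a torus action in \cite{EP3}.

\begin{lemma}\label{lem:monotone}
Let $L\subset X$ be a closed connected $e$-heavy Lagrangian with a smooth
circle action. If $u$ is a disc in $X$ bounded by an orbit, then
$\omega(u)=\kappa\mu(u)$.
\end{lemma}

\begin{proof}
For a capped one-periodic orbit with mean index $\hat\mu$, the \emph{augmented
action} $\cA-\kappa\hat\mu$ is independent of the capping. For every
Hamiltonian $H$, the number $c(e;H)$ is the action of a capped orbit with
$|\hat\mu|\le2d$ (see \cite{GG}). Call such an orbit a carrier.

Let $V$ be a closed invariant Weinstein neighborhood of $L$. Let $P$ be a
smooth function on $X$ which vanishes on $L$ and generates the cotangent lift
of the circle action on $V$. All orbits of $P$ in $V$ have the same augmented
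action $\sigma$. Evaluating on $L$ gives $\sigma=\pm(\omega(u)-\kappa\mu(u))$.

Let $b$ be an invariant function supported in the interior of $V$, with $b=1$
on $L$. For $k\in\Z$ and $s\in[0,C+1]$, the function $kP+sb$ equals $s$ on $L$.
So (Q1) gives
\begin{equation}\label{eq:bounded}
s-C\le c(e;kP+sb)\le s .
\end{equation}
For fixed $k$, these spectral numbers therefore cover $[0,1]$ as $s$ varies.
The actions of orbits outside $V$ belong to the action spectrum of $kP$, which
has measure zero. Hence, for some $s$, a carrier lies in $V$.

On $V$ the flows of $P$ and $b$ commute, so this carrier is
$t\mapsto\varphi_P^{kt}(x(t))$ for a one-periodic orbit $x$ of $sb$. Action and
mean index are additive under composition with a loop. So the augmented action
of the carrier is $k\sigma$ plus that of $x$. The latter is bounded
independently of $k$, because $s$ ranges over a compact interval. By
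\eqref{eq:bounded}, $k\sigma$ is bounded, and so $\sigma=0$.
\end{proof}

\subsection{Generation and homological mirror symmetry}

\begin{theorem}\label{thm:gen}
Let $X$ be a monotone coadjoint orbit of $Sp(n)$, $SO(n)$ or $U(n)$, and let
$e$ be a field idempotent. There are a monotone Lagrangian Gelfand--Cetlin
fiber $L$ and a rank one local system $\rho$ such that $eL_\rho$
split-generates the $e$-summand of the Fukaya category. This summand is
equivalent to $D^\pi(Cl_d)$.
\end{theorem}

\begin{proof}
Let $L\cong T^a\times L_0$ be the fiber given by Proposition
\ref{prop:heavyfiber}. Since $X$ is monotone and simply connected,
$\omega-\kappa\mu$ descends to a homomorphism $\pi_1L\to\R$. It vanishes on the
finite group $\pi_1L_0$, and on $\pi_1T^a$ by Lemma \ref{lem:monotone}. So $L$
is monotone. By Proposition \ref{prop:fibers}, it is spin and has abelian
fundamental group. Let $\rho,\rho'$ be given by Theorem \ref{thm:heavy}. Then
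$eL_\rho$ is a split-generator by Theorem \ref{thm:criterion}.

Let $B=e\,HF(L_\rho,L_\rho)$, and let $B'=\bar e\,HF(L_{\rho'},L_{\rho'})$,
computed in $\bar X$. Both are non-zero. The class $\epsilon=e\otimes\bar e$ is
a field idempotent of $Y$, and $\epsilon\Delta$ has endomorphism algebra $\C$.
By Theorem \ref{thm:criterion}, every object of the $\epsilon$-summand is a
finite sum of shifts of $\epsilon\Delta$. Applying this to
$\epsilon(L_\rho\times L_{\rho'})$ gives
\[
B\otimes B'\cong\mathrm{End}(V)
\]
for a finite-dimensional $\Z/2$-graded vector space $V$. So $B$ has no non-zero
proper graded ideal. A finite-dimensional simple superalgebra over $\C$ is
either a graded matrix algebra or the tensor product of one with $Cl_1$. In the
first case all supertraces are even, and in the second all are odd. Poincar\'e
duality gives $B$ a non-zero supertrace of parity $d$.

Thus $eL_\rho$ is a sum of shifts of one object, whose endomorphism algebra is
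$\C$ if $d$ is even and $Cl_1$ if $d$ is odd. Both algebras are intrinsically
formal \cite[Section 6]{Sh}, and the one that occurs is Morita equivalent to
$Cl_d$.
\end{proof}

\begin{corollary}\label{cor:hms}
If moreover $QH(X)$ is semisimple, then
\[
D^\pi\cF(X)_w\simeq D^\pi\mathrm{Sing}(W^{-1}(w))\qquad\text{for all }w\in\C .
\]
This applies to $LG(n,2n)$ and $OG(n,2n)$ for every $n$.
\end{corollary}

\begin{proof}
Let $m_w$ be the multiplicity of $w$ as an eigenvalue of quantum multiplication
by $c_1$. By Theorem \ref{thm:gen}, $D^\pi\cF(X)_w$ is an orthogonal sum of
$m_w$ copies of $D^\pi(Cl_d)$.

By \cite{Ri,Ch}, there is a ring isomorphism $\mathrm{Jac}(W)\cong QH(X)$ which
sends the logarithmic derivatives of $W$ in the quantum parameters to the
corresponding divisor classes. Since $W$ is weighted homogeneous, it sends $W$
to $c_1$. So the critical points of $W$ are non-degenerate, and $m_w$ of them
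lie in $W^{-1}(w)$. The category $D^\pi\mathrm{Sing}(W^{-1}(w))$ is the sum of
the categories of the completed local rings at these points \cite{Or}. Each of
those is $D^\pi(Cl_d)$ \cite{Dy}. This proves the equivalence.

Finally, $LG(n,2n)$ and $OG(n,2n)$ are cominuscule, so their quantum cohomology
is semisimple \cite{CMP}.
\end{proof}

\end{document}
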